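\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\M}{\mathbf M}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Min-max minimal hypersurfaces with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n\geq2$ and $k\geq1$, we find analytic metrics of non-negative curvature on the $(n+1)$-sphere whose $p$-th width is achieved, for each $p\leq k$, only by the equator with multiplicity $p$. Uniqueness holds among all stationary integral varifolds. Within our family of examples, the growth rate of $k$ and the required degeneracy of the equator are both sharp. The proof compares two estimates for the tilt-excess. In closed manifolds of dimension $3$ to $7$, we also determine which connected hypersurfaces, with which multiplicities, can be the only solution achieving a width.
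\end{abstract}

\maketitle

\section{Introduction}

The min-max theory of Almgren and Pitts \cite{Pi} produces minimal hypersurfaces that are counted with integer multiplicity. Different min-max values may therefore come from the same hypersurface, a difficulty that Marques--Neves \cite{MN17} and Song \cite{Song} had to overcome in proving Yau's conjecture. In dimensions $3$ to $7$, Zhou \cite{Zhou} showed that the multiplicity can be taken to be one if the metric is bumpy or has positive Ricci curvature; see also Chodosh--Mantoulidis \cite{CM}. Wang--Zhou \cite{WZ} then showed that some hypothesis is needed: in the same dimensions, they found spheres whose second width is achieved only with multiplicity two. In this paper we prove that every multiplicity can be forced, in every dimension $n+1\geq3$.

For an even integer $m\geq2$ and a real number $a\geq1$, consider the convex analytic sphere
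\[
M_a=\Big\{(x,z)\in\mb R^{n+1}\times\mb R:\ |x|^2+\frac{z^m}{a^m}=1\Big\}.
\]
Its equator $S_0=M_a\cap\{z=0\}$ is a unit $n$-sphere, whose area we denote by $\Omega_n$.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $m\geq\max\{n,3\}$ be even. There is $c=c(n,m)>0$ such that, for all $a\geq1$ and all integers $1\leq p\leq ca$,
\[
\omega_p(M_a)=p\,\Omega_n,
\]
and $S_0$ with multiplicity $p$ is the only stationary integral varifold in $M_a$ of mass $\omega_p(M_a)$.
\end{theorem}

The widths $\omega_p$ are those of Gromov \cite{Gro}, Guth \cite{Guth} and Marques--Neves \cite{MN17}; see Appendix \ref{app:widths}. The main theorem of \cite{WZ} concerns the case $p=2$, $m=2n$, $n\leq6$ with $a$ large. To our knowledge, no example forcing multiplicity three or more was known in dimension $n+1\geq3$. On surfaces, where multiplicity one fails even generically, Marx-Kuo--Sarnataro--Stryker \cite{MSS} found metrics whose $p$-th width is achieved only by $p$ copies of one geodesic.

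Neither the range of $p$ nor the condition on $m$ can be improved, apart from the value of $c$.

\begin{theorem}\label{thm:sharp}
Let $n\geq2$, let $m\geq2$ be even, and let $a\geq1$.
\begin{enumerate}
\item There is $C=C(n)$ such that $\omega_p(M_a)<p\,\Omega_n$ whenever $p\geq Ca$.
\item If $m<\max\{n,3\}$, the conclusion of Theorem \ref{thm:main} fails for every $p\geq2$. If $m<n$, then in fact $\omega_p(M_a)<p\,\Omega_n$ for every $p\geq2$.
\end{enumerate}
\end{theorem}

The second part uses a neck-opening argument in the spirit of the catenoid estimate of Ketover--Marques--Neves \cite{KMN}. It shows, for example when $m=4$ and $n=5$, that degenerate stability of the equator is not enough. The fact that sufficiently many parallel sheets cease to be optimal also plays a role in the recent work \cite{WZ2}.

\medskip
Wang--Zhou also treated the first width of projective spaces and of balls. Those results extend to higher widths.

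\begin{corollary}\label{cor:quotients}
Let $n,m,a,p$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item In $M_a/\{\pm1\}\cong\mb{RP}^{n+1}$, the only stationary integral varifold of mass $\omega_p$ is the one-sided hypersurface $S_0/\{\pm1\}$ with multiplicity $2p$.
\item Let $n\leq6$. In the ball $M_a\cap\{z\geq0\}$, the only free boundary stationary integral varifold of mass $\omega_p$ is the boundary with multiplicity $p$.
\end{enumerate}
\end{corollary}

Our method needs neither symmetry nor spherical topology. By a \emph{minimal cycle} we mean a finite sum of closed, connected, smoothly embedded minimal hypersurfaces with positive integer coefficients.

\begin{theorem}\label{thm:general}
Let $M^{n+1}$ be a closed connected manifold with $3\leq n+1\leq7$, and let $k\geq1$.
\begin{enumerate}
\item Let $\Sigma\subset M$ be a closed connected embedded hypersurface and $\gamma$ a metric on $\Sigma$. The following are equivalent:
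\begin{enumerate}[(a)]
\item there are an integer $p$ and a metric $g$ on $M$, inducing $\gamma$ on $\Sigma$, such that $k\Sigma$ is the only minimal cycle of mass $\omega_p(M,g)$;
\item $k$ is even or $\Sigma$ separates $M$.
\end{enumerate}
\item Every conformal class on $M$ contains a metric $g$ with a minimal $n$-sphere $\Sigma$ such that, for each $p\leq k$, the only minimal cycle of mass $\omega_p(M,g)$ is $p\Sigma$.
\end{enumerate}
\end{theorem}

In these dimensions, higher multiplicity can be removed from a single metric by a small perturbation \cite{Zhou}. The same is not true for families of metrics. On $S^3$, $S^4$ and $S^5$ it already fails for two-parameter families.

\begin{theorem}\label{thm:families}
Let $n\geq2$, $k\geq1$, and let $m$ be the least even integer with $m\geq\max\{n,3\}$. Among the continuous maps from the closed $(m-2)$-disk to the space of smooth metrics on $S^{n+1}$, there is a non-empty open set with the following property. The image of each map in this set contains a metric $g$ with a minimal sphere $\Sigma_g$ such that, for each $p\leq k$, the only stationary integral varifold of mass $\omega_p(S^{n+1},g)$ is $p\Sigma_g$.
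\end{theorem}

In all of these results the metric depends on the largest multiplicity required. We do not know whether one closed Riemannian manifold can force unbounded multiplicities.

\subsection*{Idea of the proof}
The argument of \cite{WZ} uses the Morse index and area bounds to describe a competitor as two sheets joined by at most two catenoids, and then estimates its area. We use no such description. Instead we show that the multiples of $S_0$ are the only stationary integral varifolds in $M_a$ of mass below a fixed multiple of $a$.

Let $V$ be such a varifold with connected support. Let $Q$ be its mass, $h$ its maximal distance from $S_0$, and $\mc E$ its tilt-excess with respect to the horizontal slices. Stretching $V$ vertically gives
\[
\mc E\leq CQ\,(h/a)^m .
\]
This is a form of Allard's tilt-excess inequality \cite{All}. The power $h^m$ replaces the usual $h^2$ because the slices are closed, so no cut-off is needed.

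For the opposite bound, we cut the region crossed by $V$ into a large multiple of $Q$ slabs of equal thickness $r$. At least half of the slabs carry little mass, and a mean value inequality shows that each of those contributes at least $C^{-1}r^m$ to $\mc E$. This is where $m\geq\max\{n,3\}$ is used. Hence
\[
\mc E\geq C^{-1}Q\,(h/Q)^m .
\]
Local bounds for the height in terms of the tilt-excess are due to Almgren \cite{Alm} and Menne \cite{Men}; see also Brena--Decio--De Lellis \cite{BDD}, whose proof likewise finds a definite amount of mass in a thin slab. Our version is global. It reaches the endpoint exponent $m=n$ when $n\geq3$, and it keeps track of $Q$.

If $Q$ is small compared with $a$, the two inequalities force $h=0$. The widths are then computed by letting $a\to\infty$.

\subsection*{Outline}
Section \ref{sec:neck} contains the upper bound for the tilt-excess. In Section \ref{sec:main} we prove Theorem \ref{thm:main} and Corollary \ref{cor:quotients}, using a height estimate whose proof is given in Section \ref{sec:height}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}, and Theorems \ref{thm:general} and \ref{thm:families} in Section \ref{sec:general}. The appendices collect what we need about widths and about the set of areas of minimal hypersurfaces.

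\section{First variation analysis}\label{sec:neck}

Let $(M^{n+1},g)$ be closed, with $n\geq2$. All varifolds are $n$-dimensional. We write $\mu$ for the weight measure of $V$, $\spt V$ for its support, and $\M(V)=\mu(M)$. A stationary integral varifold has density at least one at every point of its support. The support has finitely many components, and the restriction to each is again stationary and integral. If the support lies in a closed connected smooth hypersurface, then $V$ is an integer multiple of that hypersurface by the constancy theorem. See \cite{Si} for these facts.

Consider an open set $U\subset M$ identified with $\Sigma\times(-\ell,\ell)$, where $\Sigma$ is closed and connected, on which
\[
g=\varphi^2dt^2+g_t .
\]
Here $\varphi$ is a positive function on $U$ and $g_t$ is a metric on the leaf $\Sigma_t=\Sigma\times\{t\}$. Put
\[
\nu=\varphi^{-1}\partial_t,\qquad \mc B=\tfrac12\mc L_{\partial_t}g,\qquad \mc H=\tr_{\Sigma_t}\mc B=\partial_t\log\sqrt{\det g_t}.
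\]
Thus $\mc H/\varphi$ is the mean curvature of the leaves. We write $\|\mc B\|$ for the pointwise operator norm.

\begin{definition}\label{def:neck}
Let $m\geq\max\{n,3\}$, $K\geq1$ and $a>0$. We call $U$ an \emph{$(m,K,a)$-neck of half-length $\ell$} if:
\begin{enumerate}[(N1)]
\item $|\nabla t|\leq K$ on $U$;
\item at each $y\in U$ the injectivity radius of $M$ exceeds $1/K$, and the sectional curvature is at most $K^2$ on $B_{1/K}(y)$;
\item $|t|\,\|\mc B\|\leq1/4$ on $U$;
\item $-t\mc H\leq K(|t|/a)^m$ on $U$.
\end{enumerate}
\end{definition}

A tangent hyperplane $\Pi$ at a point of $U$ has a unit normal $\cos\theta\,\nu+\sin\theta\,e$, where $\theta\in[0,\pi/2]$ and $e$ is a unit vector tangent to the leaf. The \emph{tilt-excess} of an integral varifold $V$ in $U$ is
\[
\mc E(V)=\int_U\sin^2\theta\,d\mu,
\]
where $\theta$ is evaluated on the approximate tangent planes of $V$.

\begin{lemma}\label{lem:div}
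For every smooth function $\psi=\psi(t)$,
\[
\dv_\Pi(\psi\,\partial_t)=\psi\,\mc H+\Big(\psi'+\psi\big(\mc B(\nu,\nu)-\mc B(e,e)\big)\Big)\sin^2\theta .
\]
\end{lemma}

\begin{proof}
The left side equals $\psi'\langle\nabla^\Pi t,\partial_t\rangle+\psi\tr_\Pi\mc B$. Since $\nabla t=\varphi^{-1}\nu$ and $\partial_t=\varphi\nu$, we have $\langle\nabla^\Pi t,\partial_t\rangle=\sin^2\theta$. The metric has no mixed terms, so $\mc B(\nu,e)=0$. Hence
\[
\tr_\Pi\mc B=\mc H+\mc B(\nu,\nu)-\cos^2\theta\,\mc B(\nu,\nu)-\sin^2\theta\,\mc B(e,e).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:tilt}
Let $V\neq0$ be a stationary integral varifold whose support is contained in an $(m,K,a)$-neck $U$.
\begin{enumerate}
\item With $h=\max_{\spt V}|t|$, we have $\mc E(V)\leq2K\,\M(V)\,(h/a)^m$.
\item If $t\mc H<0$ on $U\setminus\Sigma_0$ and $\spt V$ is connected, then $\spt V$ meets $\Sigma_0$.
\end{enumerate}
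\end{proposition}

\begin{proof}
Since $\spt V$ is a compact subset of $U$, we may test stationarity with any field $\psi(t)\partial_t$. For $\psi=t$, Lemma \ref{lem:div} and (N3) give
\[
0\geq\int\Big(t\mc H+\frac12\sin^2\theta\Big)d\mu,
\]
and (1) follows from (N4).

For (2), let $\lambda=2\max_{\spt V}\|\mc B\|$. If $t>0$ on $\spt V$, then $\dv_\Pi(e^{-\lambda t}\partial_t)\leq e^{-\lambda t}\mc H<0$ there. If $t<0$ on $\spt V$, then $\dv_\Pi(e^{\lambda t}\partial_t)\geq e^{\lambda t}\mc H>0$ there. Both contradict stationarity.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix $n\geq2$ and an even $m\geq\max\{n,3\}$. Let $t$ be the signed distance to $S_0$ in $M_a$. The metric of $M_a$ is $dt^2+f(t)^2g_{S^n}$, where $f=(1-z^m/a^m)^{1/2}$. We need the following properties.

\begin{enumerate}[(A)]
\item The function $z$ is Morse on $M_a$, and its level sets have area at most $\Omega_n$.

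\item Every non-zero stationary varifold with connected support meets $S_0$. Indeed, the field $f\partial_t$ extends smoothly over the poles and has divergence $nf'$ along every hyperplane. So $\int f'\,d\mu=0$, while $tf'<0$ off $S_0$.

\item The set $\{|t|<a/4\}$ is an $(m,K,a)$-neck for some $K=K(n,m)\geq nm$. To see this, note that $|dz/dt|\leq1$ and $|z|\leq|t|$. On $\{|z|\leq a/2\}$ we have $f^2\geq1/2$, and each $z$-derivative of $f$ is bounded independently of $a\geq1$. This gives (N2), and (N1) is clear. Moreover, for $|t|<a/4$,
\begin{equation}\label{eq:model}
|t|\,\|\mc B\|=-\frac{t\mc H}{n}=\frac{|tf'|}{f}\leq\frac{m|t|\,|z|^{m-1}}{2f^2a^m}\leq m\Big(\frac{|t|}{a}\Big)^m\leq\frac18,
\end{equation}
which gives (N3) and (N4).

\item The number $\omega_p(M_a)$ is continuous in $a$, and $\liminf_{a\to\infty}\omega_p(M_a)\geq p\,\Omega_n$. Continuity follows from \eqref{eq:continuity}, using the maps $(x,z)\mapsto(x,a'z/a)$. The lower bound follows from Lemma \ref{lem:cylinder}, since $f\to1$ on bounded $t$-intervals as $a\to\infty$.
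\end{enumerate}

The remaining ingredient is the following height estimate. Its proof is postponed to Section \ref{sec:height}.

\begin{theorem}\label{thm:height}
There is $C=C(n,m,K)$ with the following property. Let $U\subset M$ be an $(m,K,a)$-neck of half-length $\ell$, and let $V$ be a stationary integral varifold in $M$ of mass $Q$. Suppose that $\spt V$ meets $\Sigma_s$ for every $s$ in a compact subinterval of $(-\ell,\ell)$ of length $h>0$. Then
\[
h\leq CQ\qquad\text{and}\qquad h^m\leq CQ^{m-1}\mc E(V).
\]
\end{theorem}

Together with Proposition \ref{prop:tilt}, it yields a rigidity theorem with no hypothesis on index or regularity.

\begin{theorem}\label{thm:rigidity}
There is $c_1=c_1(n,m,K)>0$ with the following property. Let $U\subset M$ be an $(m,K,a)$-neck of half-length $\ell$. Let $V$ be a stationary integral varifold in $M$ with $\M(V)<c_1a$, whose support is connected and meets $\Sigma_0$. If either $\spt V\subset U$ or $\M(V)<c_1\ell$, then $V$ is an integer multiple of $\Sigma_0$.
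\end{theorem}

\begin{proof}
Let $Q=\M(V)$ and $c_1=\min\{(2C)^{-1},(2KC)^{-1/m}\}$, with $C$ from Theorem \ref{thm:height}. Suppose first that $\spt V\not\subset U$. By connectedness, $\spt V$ then meets $\Sigma_s$ for all $s\in[0,\ell/2]$ or for all $s\in[-\ell/2,0]$. Hence $\ell/2\leq CQ$, contrary to $Q<c_1\ell$.

So $\spt V\subset U$ in either case. Let $h=\max_{\spt V}|t|$ and suppose that $h>0$. The interval $t(\spt V)$ contains $[0,h]$ or $[-h,0]$. Theorem \ref{thm:height} and Proposition \ref{prop:tilt}(1) give
\[
h^m\leq CQ^{m-1}\mc E(V)\leq2KC\,(Q/a)^m\,h^m<h^m,
\]
which is absurd. Thus $\spt V\subset\Sigma_0$, and the constancy theorem applies.
\end{proof}

\begin{corollary}\label{cor:gap}
There is $c_2=c_2(n,m)>0$ such that, for all $a\geq1$, every stationary integral varifold in $M_a$ of mass less than $c_2a$ is an integer multiple of $S_0$.
\end{corollary}

\begin{proof}
Take $c_2=c_1/4$. By (B) and (C), Theorem \ref{thm:rigidity} applies to each component.
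\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c=c_2/(3\Omega_n)$ and $1\leq p\leq ca$. For every $b\geq a$, property (A) and \eqref{eq:upper} give
\[
\omega_p(M_b)\leq p\,\Omega_n<c_2b/2 .
\]
By Theorem \ref{thm:minmax}(1), $\omega_p(M_b)$ is the mass of a stationary integral varifold. By Corollary \ref{cor:gap}, it is therefore an integer multiple of $\Omega_n$. By (D), the function $b\mapsto\omega_p(M_b)$ is constant on $[a,\infty)$, and its value is at least $p\,\Omega_n$. So $\omega_p(M_a)=p\,\Omega_n$. Uniqueness follows from Corollary \ref{cor:gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quotients}]
Let $b\geq a$. A stationary integral varifold in $M_b/\{\pm1\}$ lifts to one in $M_b$ with twice the mass. Next, let $V$ be a free boundary stationary integral varifold in $M_b\cap\{z\geq0\}$. This means that $\delta V$ vanishes on vector fields tangent to $S_0$. If $R$ is the reflection $z\mapsto-z$, then $\delta(V+R_\#V)(X)=\delta V(X+R_*X)=0$ for every vector field $X$ on $M_b$. So $V+R_\#V$ is stationary and integral, with twice the mass of $V$.

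In both spaces, Corollary \ref{cor:gap} now shows that a varifold of the stated kind with mass less than $c_2b/2$ is an integer multiple of $S_0/\{\pm1\}$, respectively of $S_0$. Polynomials in $z^2$, respectively in $z$, give sweepouts showing that $\omega_p\leq p\,\Omega_n<c_2b/2$. By Theorem \ref{thm:minmax}(1) and (4), $\omega_p$ is a multiple of $\Omega_n/2$, so by continuity it is independent of $b$. Lemma \ref{lem:cylinder}, applied in $\{t>0\}$ as $b\to\infty$, gives $\omega_p=p\,\Omega_n$. This determines the multiplicities.
\end{proof}

\section{Upper bounds for the height}\label{sec:height}

In this section we prove Theorem \ref{thm:height}. Only (N1) and (N2) are used. Put $\rho_0=1/K\leq1$. Fix a smooth non-increasing function $\eta:\mb R\to[0,1]$ with $\eta=1$ on $(-\infty,1/2]$ and $\eta=0$ on $[1,\infty)$. We write $\|\cdot\|_2$ for the norm of $L^2(\mu)$ and $\nabla^V$ for the tangential gradient.

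\subsection{A mean value inequality}
The next lemma is an $L^2$ variant of the weighted monotonicity formula in \cite[\S18]{Si}.

\begin{lemma}\label{lem:mean}
There is $c_0=c_0(n)>0$ with the following property. Let $V$ be a stationary integral varifold in $M$ and let $y\in U\cap\spt V$. If $u\in C^1(M)$ equals $1$ on $B_\sigma(y)$, where $0<\sigma\leq\rho_0$, then
\[
c_0\leq\rho_0^{-n/2}\|u\|_2+\|\nabla^Vu\|_2\int_\sigma^{\rho_0}\rho^{-n/2}\,d\rho .
\]
\end{lemma}

\begin{proof}
Let $d=\dist(y,\cdot)$. By (N2) and Hessian comparison, on $B_{\rho_0}(y)$ we have
\[
\nabla^2(d^2/2)\geq Kd\cot(Kd)\,g\geq(1-Kd)\,g .
\]
For $0<\rho\leq\rho_0$ put
\[
J(\rho)=\int u^2\eta(d/\rho)\,d\mu>0,\qquad D(\rho)=\Big(\int_{B_\rho(y)}|\nabla^Vu|^2\,d\mu\Big)^{1/2}.
\]
Test stationarity with $u^2\eta(d/\rho)\,d\,\nabla d$. Using $\eta'\leq0$, $|\nabla^Vd|\leq1$ and the Cauchy--Schwarz inequality, we obtain
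\begin{align*}
0&=\int\Big(u^2\eta\,\dv_V(d\,\nabla d)+u^2\eta'\,\frac d\rho\,|\nabla^Vd|^2+2u\eta\,d\,\langle\nabla^Vu,\nabla d\rangle\Big)d\mu\\
&\geq n(1-K\rho)J-\rho J'-2\rho J^{1/2}D .
\end{align*}
Therefore the function $G(\rho)=e^{nK\rho/2}\rho^{-n/2}J(\rho)^{1/2}$ satisfies
\[
G'(\rho)\geq-e^{n/2}\rho^{-n/2}D(\rho).
\]
Here $D=0$ on $(0,\sigma]$, and $D\leq\|\nabla^Vu\|_2$ everywhere. Since the density at $y$ is at least one, $\liminf_{\rho\to0}G(\rho)^2\geq2^{-n}|B^n|$, where $|B^n|$ is the volume of the Euclidean unit $n$-ball. Also $G(\rho_0)\leq e^{n/2}\rho_0^{-n/2}\|u\|_2$. Integrating over $(0,\rho_0)$ gives the lemma with $c_0^2=(2e)^{-n}|B^n|$.
\end{proof}

\subsection{Slabs of small mass}
We apply the lemma to functions of $t$ alone, whose tangential gradients are controlled by the tilt.

\begin{proof}[Proof of Theorem \ref{thm:height}]
Below, $C$ denotes constants depending only on $n,m,K$. Let $\delta=c_0^2\rho_0^n/4$. Lemma \ref{lem:mean} with $u\equiv1$ gives $Q\geq4\delta$. So we can choose an integer $N$ with
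\[
2Q/\delta\leq N\leq3Q/\delta .
\]
Divide the given interval into $N$ intervals of length $r=h/N$. Their interiors define disjoint open slabs in $U$. Since the total mass is $Q$, at least $N/2$ of the slabs have $\mu$-measure at most $\delta$.

Let $W=\{|t-s|<r/2\}$ be one of these, and choose $y\in\Sigma_s\cap\spt V$. The function $u=\eta(3|t-s|/r)$ has compact support in $W$, so it extends by zero to a smooth function on $M$. By (N1) and the choice of $W$,
\[
u=1\ \text{ on }B_{\rho_0r/6}(y),\qquad|\nabla^Vu|\leq\frac Cr\sin\theta,\qquad\rho_0^{-n/2}\|u\|_2\leq\frac{c_0}2 .
\]
Lemma \ref{lem:mean} with $\sigma=\rho_0\min\{r/6,1\}$ gives
\begin{equation}\label{eq:slab}
\frac{c_0}2\leq\|\nabla^Vu\|_2\int_\sigma^{\rho_0}\rho^{-n/2}\,d\rho .
\end{equation}
In particular $\sigma<\rho_0$, that is, $r<6$. Hence $h=Nr\leq18Q/\delta$, which is the first assertion.

Since $\rho_0\leq1$, $m\geq n$ and $m>2$,
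\[
\int_\sigma^{\rho_0}\rho^{-n/2}\,d\rho\leq\int_\sigma^\infty\rho^{-m/2}\,d\rho\leq Cr^{1-m/2}.
\]
So \eqref{eq:slab} implies $r^m\leq C\int_W\sin^2\theta\,d\mu$. Summing over the slabs of small mass, we get $Nr^m\leq C\mc E(V)$. Thus
\[
h^m=N^{m-1}\cdot Nr^m\leq CQ^{m-1}\mc E(V).\qedhere
\]
\end{proof}

\section{Sharpness}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} by writing down sweepouts of the type described in Appendix \ref{app:widths}. In this section, $P$ is a non-zero real polynomial of degree at most $p$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
The set $Y=M_a\cap\{x_1=0\}$ bounds a convex subset of $\overline{B^n}\times[-a,a]$, so $\Area(Y)\leq C(n)a$. Let $F=z$ on $\{x_1>0\}$ and $F=z+3a$ on $\{x_1\leq0\}$. Each non-empty level set of $F$ is half of a horizontal slice. The boundary of $\{P\circ F<0\}$ lies in the union of $Y$ and at most $p$ such halves. Therefore
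\[
\omega_p(M_a)\leq\frac p2\,\Omega_n+C(n)a,
\]
which is less than $p\,\Omega_n$ when $p>2C(n)a/\Omega_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
If $m=n=2$, then $M_a$ is an ellipsoid and has positive Ricci curvature. By Theorem \ref{thm:minmax}(3), each width is achieved with multiplicity one, so uniqueness of $pS_0$ fails for $p\geq2$.

Now let $m<n$ and $p\geq2$. We will choose $\Lambda=\Lambda(n)\geq1$, and then $h>0$ small with $\Lambda h\leq1/4$. Let $D_\sigma\subset S^n$ be the open geodesic ball of radius $\sigma$ about a fixed point, with $D_0=\emptyset$, and put
\[
T_\sigma=\{(x,z)\in M_a:\ |z|<2h,\ x/|x|\in D_\sigma\}.
\]
Let $R(P)$ be the largest modulus of a complex root of $P$ if $\deg P=p$, and let $R(P)=\infty$ otherwise. Define
\[
\sigma(P)=\Lambda\min\big\{h,\ \max\{2h-R(P),0\}\big\}.
\]
The set $\{R\leq2h\}$ is compact in the affine chart $\{\deg P=p\}$ of $\mb{RP}^p$, so $\sigma$ is continuous on $\mb{RP}^p$. Let $E_P=\{P(z)<0\}$ and
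\[
E_P'=\begin{cases}E_P\setminus T_{\sigma(P)}&\text{if the leading coefficient of $P$ is positive},\\ E_P\cup T_{\sigma(P)}&\text{if it is negative}.\end{cases}
\]
Then $E'_P$ is continuous in $L^1$, and $E'_{-P}$ is the complement of $E'_P$ up to a null set. Thus $[P]\mapsto\partial E_P'$ is a $p$-sweepout. To estimate its mass, we may assume that $P$ is monic.

\medskip
\noindent\emph{Case I: $R(P)\leq h$.} Here $\sigma=\Lambda h$, and $P>0$ near $z=2h$. So $\partial E'_P$ lies in the union of three sets: the parts outside $T_\sigma$ of at most $p$ slices, the bottom face of $T_\sigma$, and its lateral boundary. With a constant $C_1=C_1(n)\geq1$, for small $h$ we get
\begin{align*}
\M(\partial E_P')&\leq p\big(\Omega_n-\Area(D_\sigma)\big)+\Area(D_\sigma)+C_1h\sigma^{n-1}\\
&\leq p\,\Omega_n-C_1^{-1}\sigma^n+C_1h\sigma^{n-1}.
\end{align*}
Taking $\Lambda=2C_1^2$ gives $\M(\partial E_P')\leq p\,\Omega_n-h^n$.

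\medskip
\noindent\emph{Case II: $R(P)>h$.} Either $P$ has fewer than $p$ real roots, or it has a real root of modulus greater than $h$. A slice with $|z|\geq h$ has area at most $\Omega_n(1-h^m/a^m)$. Hence
\[
\M(\partial E'_P)\leq\M(\partial E_P)+\M(\partial T_{\sigma(P)})\leq p\,\Omega_n-\Omega_n(h/a)^m+C(n)h^n .
\]
As $m<n$, this is at most $p\,\Omega_n-h^n$ when $h$ is small enough.

\medskip
The two cases give $\omega_p(M_a)\leq p\,\Omega_n-h^n$.
\end{proof}

\section{Examples without symmetry}\label{sec:general}

\subsection{Prescribed hypersurfaces}
For a metric $g$, let $Z(g)$ be the set of masses of its minimal cycles, including $0$. This set has measure zero by Lemma \ref{lem:sard}. We use the fact that a continuous function on an interval with values in a null set is constant. Irie--Marques--Neves \cite{IMN} used the same principle for widths, with a countable set.

\begin{proof}[Proof of Theorem \ref{thm:general}(1)]
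Assume (a). By Theorem \ref{thm:minmax}(3), there are metrics $g_i\to g$ and $g_i$-minimal boundaries $\Gamma_i$ of index at most $p$ and area $\omega_p(M,g_i)$. We apply Sharp's compactness theorem \cite{Sharp} to their components. A subsequence of $\Gamma_i$ converges to a minimal cycle of mass $\omega_p(M,g)$, smoothly with multiplicity away from finitely many points. This cycle must be $k\Sigma$. If $\Sigma$ does not separate, some loop avoids those points and crosses $\Sigma$ exactly once, transversally. For large $i$ it crosses $\Gamma_i$ exactly $k$ times. Since $\Gamma_i$ is a boundary, $k$ is even. This proves (b).

Now assume (b). If $\Sigma$ is two-sided, put $\hat\Sigma=\Sigma$ and $p=k$. If it is one-sided, let $\hat\Sigma$ be its unit normal bundle, a connected double cover, and put $p=k/2$. Let $A=\Area_\gamma(\hat\Sigma)$, so that $pA=k\Area_\gamma(\Sigma)$.

\medskip
\noindent\emph{Step 1: the metrics.} A closed tubular neighborhood $T$ of $\Sigma$ is $\Sigma\times[-3,3]$ or $(\hat\Sigma\times[-3,3])/\{\pm1\}$. Choose a metric $g_0$ on $M$ equal to $dt^2+\gamma$ on $T$. Choose a smooth map $F$ on $M$, with non-degenerate critical points outside $T$, as follows:
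\begin{itemize}
\item if $\Sigma$ separates, $F$ is real-valued, $F=t$ on $T$, and $|F|>3$ off $T$;
\item if $\Sigma$ is one-sided, $F$ is real-valued, $F=t^2$ on $T$, and $F>9$ off $T$;
\item otherwise, $F$ takes values in $\mb R/8\mb Z$, $F=t$ on $T$, and $F\in(3,5)$ off $T$.
\end{itemize}
Let $C_0$ bound the $g_0$-areas of the level sets of $F$. Since $Z(g_0)$ is null, there is $\epsilon\in(0,1)$ with
\begin{equation}\label{eq:epsilon}
\epsilon^nC_0\leq A,\qquad j\Area_\gamma(\Sigma)\notin\epsilon^nZ(g_0)\ \text{ for all integers }j\geq1 .
\end{equation}
Fix a smooth even function $f:\mb R\to[\epsilon,1]$ with $f=1-t^{2n}$ near $0$, $f'<0$ on $(0,2)$, and $f=\epsilon$ on $[2,\infty)$. Fix a smooth even function $\chi:\mb R\to[0,1]$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. For $a\geq1$ define
\[
g_a=\big(\epsilon+(a-\epsilon)\chi(t)\big)^2dt^2+f(t)^2\gamma\ \text{ on }T,\qquad g_a=\epsilon^2g_0\ \text{ off }T .
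\]

\medskip
\noindent\emph{Step 2: minimal cycles of small mass.} Choose $\tau\in(0,1/2)$ such that $|tf'/f|\leq1/8$ for $|t|\leq\tau$. In the coordinate $s=at$ we have $g_a=ds^2+f(s/a)^2\gamma$ for $|s|\leq a$. If $\Sigma$ is two-sided, $\{|s|<\tau a\}$ is therefore a $(2n,K,a)$-neck, with $K$ independent of $a$. If $\Sigma$ is one-sided, the same holds in the double cover of $M$ obtained by doubling $M$ cut along $\Sigma$, and we lift hypersurfaces to this cover. In either case, Theorem \ref{thm:rigidity} gives $c>0$, independent of $a$, such that a closed connected minimal hypersurface $\Gamma\neq\Sigma$ of area less than $ca$ is disjoint from $\Sigma$.

Such a $\Gamma$ does not meet $\{|t|<2\}$. Otherwise, at a minimum point of $|t|$ on $\Gamma$, it would touch a leaf from the side into which the non-zero mean curvature vector of that leaf points. This contradicts the maximum principle. So $\Gamma$ lies in the region where $g_a=\epsilon^2g_0$. It follows that every minimal cycle of mass less than $ca$ has the form
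\begin{equation}\label{eq:cycles}
j\Sigma+W,\qquad j\geq0,\quad\M(W)\in\epsilon^nZ(g_0).
\end{equation}

\medskip
\noindent\emph{Step 3: the width.} By \eqref{eq:epsilon}, every level set of $F$ has $g_a$-area at most $A$. Hence $\omega_p(M,g_a)\leq pA$ by \eqref{eq:upper}; note that $p$ is even when $F$ is circle-valued. For $a>pA/c$, Theorem \ref{thm:minmax}(2) and \eqref{eq:cycles} show that the continuous function $a\mapsto\omega_p(M,g_a)$ takes values in the null set
\[
\bigcup_{j\geq0}\big(j\Area_\gamma(\Sigma)+\epsilon^nZ(g_0)\big).
\]
So it is constant. Letting $a\to\infty$ and applying Lemma \ref{lem:cylinder} with cross-section $\hat\Sigma$, we find that its value is $pA=k\Area_\gamma(\Sigma)$. If a cycle \eqref{eq:cycles} has this mass, then $\M(W)=(k-j)\Area_\gamma(\Sigma)$. By \eqref{eq:epsilon}, this forces $j=k$ and $W=0$.
\end{proof}

\subsection{Prescribed conformal classes}
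Here the neck is made from a small punctured ball.

\begin{proof}[Proof of Theorem \ref{thm:general}(2)]
Take $o\in M$ and a metric $g_0$ in the given class, scaled so that the injectivity radius at $o$ exceeds $2$. Put $t=\log\dist(o,\cdot)$. On the punctured ball $\{-\infty<t\leq0\}$ we have $g_0=e^{2t}(dt^2+h_t)$, where $h_t=g_{S^n}+O(e^{2t})$ with all derivatives. The area form of $h_t$ is $\Theta$ times the round one, where $\Theta=1+O(e^{2t})$ is the volume density in normal coordinates. In particular, $\Theta$ is smooth across $o$.

Let $\hat g$ be a metric on $M\setminus\{o\}$ that is conformal to $g_0$ and equals $\Theta^{-2/n}(dt^2+h_t)$ for $t\leq0$. In this metric, every leaf $\{t=\text{const}\leq0\}$ has the area form of the unit sphere. Let $F$ be a Morse function on $M$ that equals $\dist(o,\cdot)^2$ on the closed unit ball and exceeds $1$ elsewhere. Choose $\epsilon,f,\tau$ as in the previous proof, with $\hat g$ in place of $g_0$ and with $\Omega_n$ in place of both $A$ and $\Area_\gamma(\Sigma)$.

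Let $\beta$ be a smooth function with $\beta=0$ on $[0,\infty)$, $\beta'>0$ on $(-\infty,0)$, and $\beta(s)=s$ for $s\leq-1$. For $a\geq1$ put $g_a=f_a^2\hat g$, where
\[
f_a=f(2+t/a)\,e^{\beta(t+3a)}\ \text{ for }t\leq0,\qquad f_a=\epsilon\ \text{ elsewhere}.
\]
For $t\leq-4a$ we have $g_a=\epsilon^2e^{6a}\Theta^{-2/n}g_0$. So $g_a$ is a continuous family of smooth metrics on $M$ in the given conformal class.

Let $s=t+2a$ and $\Sigma=\{s=0\}$. For $t<0$ we have $\mc H=nf_a'/f_a$, and hence $s\mc H<0$ off $\Sigma$. On $\{|s|<\tau a\}$ we have $f_a=f(s/a)$ and $\|\mc B\|\leq|f_a'/f_a|+Ce^{-2a}$. For large $a$ this set is therefore a $(2n,K,a)$-neck, with $K$ independent of $a$. On bounded $s$-intervals, $g_a$ converges to $ds^2+g_{S^n}$ as $a\to\infty$.

By the maximum principle, a closed connected minimal hypersurface disjoint from $\Sigma$ avoids the open unit ball of $g_0$ about $o$. It thus lies where $g_a=\epsilon^2\hat g$. With Theorem \ref{thm:rigidity}, this gives \eqref{eq:cycles} with $Z(\hat g)$ in place of $Z(g_0)$. Step 3 of the previous proof now applies to every $p\leq k$ once $a$ is large.
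\end{proof}

\subsection{Families of metrics}
Near the metric of $M_a$, the conclusion of Theorem \ref{thm:main} persists under $m-2$ scalar conditions.

\begin{proof}[Proof of Theorem \ref{thm:families}]
Let $K$ be as in property (C), and put $Q=(k+1)\Omega_n$. Fix $a\geq1$ so large that $k\leq ca$, $Q<c_2a$ and $Q<c_1(n,m,2K)\,a$. Let $g_0=dt^2+f^2g_{S^n}$ be the metric of $M_a$.

\medskip
\noindent\emph{Step 1: the conditions.} The Jacobi operator of $S_0$ is the Laplacian, which is invertible on functions of mean zero. The implicit function theorem gives $\delta\in(0,a/8)$ and a neighborhood $\mc U$ of $g_0$ with the following property. For $g\in\mc U$ and $|s|\leq\delta$, there is a unique small function $v_{g,s}$ on $S^n$ of mean zero such that the graph $\{t=s+v_{g,s}\}$ has constant $g$-mean curvature. Call this constant $H(g,s)$. The function $(s,x)\mapsto v_{g,s}(x)$ depends continuously on $g$ in the smooth topology, and it vanishes for $g=g_0$.

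For $g$ close to $g_0$, the graphs thus form a foliation. Its orthogonal trajectories give coordinates in which $g=\varphi^2ds^2+g_s$ and $\mc H=\varphi H(g,s)$. These coordinates converge smoothly to the original ones as $g\to g_0$.

We have $H(g_0,s)=nf'/f=-\kappa s^{m-1}+O(s^m)$, where $\kappa=nm/(2a^m)$. After shrinking $\delta$ and then $\mc U$, we may assume that
\begin{equation}\label{eq:taylor}
\frac\kappa2\leq-\frac{\partial_s^{m-1}H(g,s)}{(m-1)!}\leq2\kappa\qquad\text{for }g\in\mc U,\ |s|\leq\delta,
\end{equation}
and that $\partial_s^{m-2}H(g,\cdot)$ has a zero $s(g)\in(-\delta/4,\delta/4)$. By \eqref{eq:taylor}, this zero is unique and continuous in $g$, and $s(g_0)=0$. Define a continuous map
\[
\Psi:\mc U\to\mb R^{m-2},\qquad\Psi(g)=\Big(\frac1{j!}\,\partial_s^jH\big(g,s(g)\big)\Big)_{j=0}^{m-3}.
\]

\medskip
\noindent\emph{Step 2: zeros of $\Psi$ near $g_0$ have the required property.} Suppose that $\Psi(g)=0$. Put $\bar t=s-s(g)$ and $\Sigma_g=\{\bar t=0\}$. Taylor's theorem and \eqref{eq:taylor} give
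\[
\tfrac12\kappa\,\bar t^{\,m}\leq-\bar t\,H(g,s)\leq2\kappa\,\bar t^{\,m}.
\]
If $g$ is close enough to $g_0$, then $1/2\leq\varphi\leq2$. By (C) and \eqref{eq:model}, the set $U_g=\{|\bar t|<\delta/2\}$ is then an $(m,2K,a)$-neck on which $\bar t\mc H<0$ off $\Sigma_g$.

Moreover, if $g$ is close enough to $g_0$, every $g$-stationary integral varifold of mass at most $Q$ is supported in $U_g$. Otherwise, Allard's compactness theorem \cite{All} and the monotonicity formula would give a $g_0$-stationary integral varifold of mass at most $Q$ that is not supported in $S_0$. This contradicts Corollary \ref{cor:gap}. By Proposition \ref{prop:tilt}(2) and Theorem \ref{thm:rigidity}, applied to each component, all such varifolds are multiples of $\Sigma_g$.

As $g\to g_0$, we have $\Area_g(\Sigma_g)\to\Omega_n$ and $\omega_p(S^{n+1},g)\to p\,\Omega_n$ for $p\leq k$. By Theorem \ref{thm:minmax}(1), it follows that $\omega_p(S^{n+1},g)=p\Area_g(\Sigma_g)$ for $g$ close to $g_0$. We shrink the open set $\mc U$ so that all of this holds at every zero of $\Psi$.

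\medskip
\noindent\emph{Step 3: the families.} Let $\chi(t)$ be a cut-off function supported in $(-a/4,a/4)$ and equal to $1$ near $[-\delta,\delta]$. For $b\in\mb R^{m-2}$, let $G_0(b)$ be the metric obtained from $g_0$ by replacing $f$ with
\[
f(t)\exp\Big(\frac{\chi(t)}n\sum_{j=0}^{m-3}\frac{b_j\,t^{j+1}}{j+1}\Big).
\]
Choose $r>0$ such that $G_0(b)\in\mc U$ for $|b|\leq r$. The slices still have constant mean curvature, so $H(G_0(b),s)=H(g_0,s)+\sum_jb_js^j$. Hence $s(G_0(b))=0$ and $\Psi(G_0(b))=b$.

The continuous maps $G:\{|b|\leq r\}\to\mc U$ with $|\Psi(G(b))-b|<r$ for all $b$ form an open set containing $G_0$. For each of them, Brouwer's theorem gives a fixed point of $b\mapsto b-\Psi(G(b))$. At this point $\Psi(G(b))=0$, and Step 2 applies.
\end{proof}

\appendix

\section{Widths}\label{app:widths}

Let $(M^{n+1},g)$ be compact and connected. Let $\mc Z$ be the space of mod $2$ boundaries of sets of finite perimeter, with the flat topology. If $\partial M\neq\emptyset$, boundaries are taken relative to $\partial M$. The map $E\mapsto\partial E$ is a double cover of $\mc Z$, and it defines a class $\bar\lambda\in H^1(\mc Z;\mb Z_2)$; see \cite{MN21}. A \emph{$p$-sweepout} is a continuous map $\Phi:X\to\mc Z$ from a finite complex such that $\Phi^*\bar\lambda^p\neq0$ and mass does not concentrate. The latter means that $\sup_{x,y}\|\Phi(x)\|(B_r(y))\to0$ as $r\to0$. The $p$-th width is
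\[
\omega_p(M,g)=\inf_\Phi\ \sup_{x\in X}\M(\Phi(x)).
\]
The class of sweepouts does not depend on $g$. Hence
\begin{equation}\label{eq:continuity}
g\leq\lambda^2g'\quad\Longrightarrow\quad\omega_p(M,g)\leq\lambda^n\omega_p(M,g'),
\end{equation}
and $\omega_p$ is continuous in the metric. We quote the following results of min-max theory.

\begin{theorem}\label{thm:minmax}
Let $n\geq2$ and $p\geq1$. In \textup{(1)--(3)}, $M$ is closed.
\begin{enumerate}
\item \textup{(\cite{Pi,SS,MN17,Li})} The width $\omega_p$ is the mass of a stationary integral varifold.
\item \textup{(\cite{MN16,IMN})} If $n\leq6$, then $\omega_p$ is the mass of a minimal cycle.
\item \textup{(\cite{Zhou}; see also \cite[\S5]{CL})} Let $n\leq6$. For a $C^\infty$-dense set of metrics, $\omega_p$ is the area of a closed embedded minimal hypersurface of multiplicity one and index at most $p$ that is a mod $2$ boundary. For metrics of positive Ricci curvature, $\omega_p$ is achieved with multiplicity one.
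\item \textup{(\cite{GLWZ})} If $n\leq6$ and $\partial M\neq\emptyset$, then $\omega_p$ is the mass of an integral varifold that is stationary for vector fields tangent to $\partial M$.
\end{enumerate}
\end{theorem}

Our upper bounds use the polynomial construction of \cite{Guth} and \cite[proof of Theorem 5.1]{MN17}. Let $P\mapsto E_P$ be an $L^1$-continuous map from the unit sphere of a $(p+1)$-dimensional vector space to sets of finite perimeter, with $E_{-P}=M\setminus E_P$ up to null sets. Then $[P]\mapsto\partial E_P$ pulls $\bar\lambda$ back to the generator of $H^1(\mb{RP}^p;\mb Z_2)$. So it is a $p$-sweepout, provided that mass does not concentrate. This holds for all families in this paper, because their members have area at most $Cr^n$ in balls of radius $r$, with $C$ depending only on the family.

In particular, let $F$ be a Morse function, or one of the functions above that are Morse except for a fold along a hypersurface. Take $E_P=\{P\circ F<0\}$, where $P$ ranges over the polynomials of degree at most $p$. Since $P$ has at most $p$ zeros,
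\begin{equation}\label{eq:upper}
\omega_p(M,g)\leq p\,\sup_s\Area\big(F^{-1}(s)\big).
\end{equation}
If $F$ is circle-valued and $p$ is even, the same bound follows from trigonometric polynomials of degree at most $p/2$.

The lower bound below is a form of Song's computation of the widths of a cylinder \cite{Song}. We prove it by the bisection method of Gromov and Guth.

\begin{lemma}\label{lem:cylinder}
Let $(\Sigma^n,\gamma)$ be closed and connected, with area $A$ and Cheeger constant $\mathfrak h>0$. Suppose that $M$ contains an open set $\Sigma\times(0,pL)$ on which $g\geq\lambda^2(dt^2+\gamma)$. Then
\[
\omega_p(M,g)\geq\lambda^npA\Big(1-\frac4{\mathfrak hL}\Big).
\]
\end{lemma}

\begin{proof}
Divide the set into $p$ cylinders $Y_1,\dots,Y_p$ of length $L$. Volumes and perimeters in $Y_i$ refer to the product metric. Let $\Phi:X\to\mc Z$ be a $p$-sweepout. On the double cover $\{(x,E):\partial E=\Phi(x)\}$ of $X$, the map
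\[
(x,E)\mapsto\big(|Y_i\cap E|-|Y_i\setminus E|\big)_{i=1}^p\in\mb R^p
\]
is continuous and odd. If it had no zero, $\Phi^*\bar\lambda$ would be pulled back from $\mb{RP}^{p-1}$, and its $p$-th power would vanish. So there is $x$ with $\Phi(x)=\partial E$, where $E$ bisects every $Y_i$.

It suffices to show that the perimeter $\mc P$ of $E$ in $Y_i\cong\Sigma\times(0,L)$ is at least $A(1-4/(\mathfrak hL))$. We may assume that $\mc P\leq A$. Let $v(t)$ be the fraction of $\Sigma\times\{t\}$ that lies in $E$, so that $\int v=\int(1-v)=L/2$. Slicing and the definition of $\mathfrak h$ give
\[
A\geq\mc P\geq\mathfrak hA\int_0^L\min\{v,1-v\}\,dt\geq\mathfrak hA\int_0^Lv(1-v)\,dt .
\]
Let $v^-$ and $v^+$ be the essential infimum and supremum of $v$. The last integral is at least $v^-L/2$, and at least $(1-v^+)L/2$. Hence $v^+-v^-\geq1-4/(\mathfrak hL)$. Finally, $\mc P$ is at least $A$ times the total variation of $v$, which is at least $v^+-v^-$.
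\end{proof}

\section{Areas of minimal hypersurfaces}\label{app:sard}

\begin{lemma}\label{lem:sard}
For any smooth Riemannian manifold $(M,g)$, not necessarily compact, the set $Z(g)$ of masses of minimal cycles has Lebesgue measure zero.
\end{lemma}

\begin{proof}
We use the standard finite-dimensional reduction; compare \cite{Whi}. Let $\Gamma$ be a closed embedded minimal hypersurface, and let $\mc K$ be its space of normal Jacobi fields. For a small normal section $u$, let $\mc M(u)$ be the $L^2(\Gamma)$-gradient of the area of the graph of $u$. By the implicit function theorem in $C^{2,\alpha}$, for each small $\xi\in\mc K$ there is a unique small $w(\xi)\perp\mc K$ with $\mc M(\xi+w(\xi))\in\mc K$. The area $\mc A_\Gamma(\xi)$ of the graph of $\xi+w(\xi)$ is a $C^\infty$ function of $\xi$. Every minimal hypersurface sufficiently $C^3$-close to $\Gamma$ is such a graph, with $\xi$ a critical point of $\mc A_\Gamma$.

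The space of closed hypersurfaces with the $C^3$ topology is second countable. So countably many of these neighborhoods, centered at $\Gamma_1,\Gamma_2,\dots$, contain all closed embedded minimal hypersurfaces. List the terms of a minimal cycle with repetition. Its mass is then a critical value of one of the countably many smooth functions
\[
(\xi_1,\dots,\xi_l)\mapsto\mc A_{\Gamma_{i_1}}(\xi_1)+\dots+\mc A_{\Gamma_{i_l}}(\xi_l).
\]
Their domains are finite-dimensional, so Sard's theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{BDD} C. Brena, S. Decio and C. De Lellis, \emph{Remarks and conjectures on stationary varifolds}, arXiv:2503.00651.

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. (2) 191 (2020), 213--328.

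\bibitem{CL} A. C.-P. Chu and Y. Li, \emph{Strong multiplicity one theorems and homological min-max theory}, arXiv:2309.07741.

\bibitem{Gro} M. Gromov, \emph{Dimension, nonlinear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

\bibitem{GLWZ} Q. Guang, M. M.-C. Li, Z. Wang and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications}, Math. Ann. 379 (2021), 1395--1424.

\bibitem{Guth} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009), 1917--1987.

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. (2) 187 (2018), 963--972.

\bibitem{KMN} D. Ketover, F. C. Marques and A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. 115 (2020), 1--26.

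\bibitem{Li} Y. Li, \emph{Existence of infinitely many minimal hypersurfaces in higher-dimensional closed manifolds with generic metrics}, J. Differential Geom. 124 (2023), 381--395.

\bibitem{MN16} F. C. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016), 463--511.

\bibitem{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017), 577--616.

\bibitem{MN21} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces}, Adv. Math. 378 (2021), 107527.

\bibitem{MSS} J. Marx-Kuo, L. Sarnataro and D. Stryker, \emph{Index, intersections, and multiplicity of min-max geodesics}, arXiv:2410.02580.

\bibitem{Men} U. Menne, \emph{A Sobolev Poincar\'e type inequality for integral varifolds}, Calc. Var. Partial Differential Equations 38 (2010), 369--408.

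\bibitem{Pi} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes 27, Princeton University Press, 1981.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{Sharp} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017), 317--339.

\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. (2) 197 (2023), 859--895.

\bibitem{WZ} Z. Wang and X. Zhou, \emph{Min-max minimal hypersurfaces with higher multiplicity}, arXiv:2201.06154.

\bibitem{WZ2} Z. Wang and X. Zhou, \emph{Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric}, arXiv:2607.08631.

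\bibitem{Whi} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991), 161--200.

\bibitem{Zhou} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. (2) 192 (2020), 767--820.

\end{thebibliography}

\end{document}
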